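\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\kk}{\mathfrak k}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\tN}{\widetilde N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2.\par\smallskip}

\title[Yang--Mills blow up without symmetry]{Codimension three blow up and instability for the critical Yang--Mills problem without symmetry}
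\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the collapse of an instanton under the energy critical $SU(2)$ Yang--Mills equation on $\R^{1+4}$, with no symmetry assumption. We prove a dichotomy in an open set of smooth data which contains the equivariant blow up data of Rapha\"el and Rodnianski. Data on a Lipschitz manifold of codimension three blow up in finite time by concentrating one Lorentz boosted instanton. For all other data the collapse stops at a positive scale and the instanton expands again. Thus the regime which is stable among equivariant fields is unstable for the full equation.
\end{abstract}

\maketitle

\section{Introduction}

We consider the Yang--Mills equation
\begin{equation}\label{YM}
D^\mu F_{\mu\nu}=0,\qquad F_{\mu\nu}=\pa_\mu A_\nu-\pa_\nu A_\mu+[A_\mu,A_\nu],\qquad D_\mu=\pa_\mu+[A_\mu,\cdot\,],
\end{equation}
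for an $su(2)$-valued connection on Minkowski space $\R^{1+4}$. Write $E_j=F_{0j}$ and $B=(F_{jk})$. The energy $\frac12\int(|E|^2+|B|^2)$ is conserved, and it is invariant under the scaling of the equation. The nontrivial static solution of least energy is the instanton $Q$ of \cite{BPST}. We denote its energy by $m_0$.

Krieger and Tataru \cite{KT} proved global regularity for small energy. Oh and Tataru \cite{OT} proved that a large solution can become singular only by concentrating a Lorentz transform of a static solution. Singular solutions have been constructed in the $SO(4)$-equivariant class, where \eqref{YM} reduces to
\begin{equation}\label{eqv}
\pa_t^2u-\pa_r^2u-\frac{\pa_ru}r-\frac{2u(1-u^2)}{r^2}=0 .
\end{equation}
Krieger, Schlag and Tataru \cite{KST} found a continuum of blow up rates for \eqref{eqv}. Building on the work of Rodnianski and Sterbenz \cite{RS} on wave maps, Rapha\"el and Rodnianski \cite{RR} found an open set of data for \eqref{eqv} whose solutions concentrate $Q$ at the scale
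\begin{equation}\label{rate}
\lambda(t)\sim c\,(T_*-t)\,|\log(T_*-t)|^{-1/2}
\end{equation}
predicted in \cite{BOS}. Much more is now known about \eqref{eqv} and about the closely related equivariant wave maps; see \cite{JL,JYZ,KP} and the references there.

These works do not say whether stable blow up survives when the symmetry is removed. The question is raised for wave maps in \cite{RR}, and it is equally basic for \eqref{YM}. For wave maps, Krieger, Miao and Schlag \cite{KMS} proved that certain blow up solutions of limited regularity persist under a class of non symmetric perturbations. There the rigidity is attributed to a shock on the light cone. Smooth blow up is instead expected to be destroyed by a rotation of the soliton \cite[Remark 1.6]{K}. This mechanism appears in \cite{BW,MRR} for Landau--Lifshitz and Schr\"odinger maps, and it is exhibited in \cite{KK} for the equivariant Chern--Simons--Schr\"odinger equation. Blow up without symmetry for the harmonic map heat flow is constructed in \cite{DPW}. For \eqref{YM} we know of no description of the flow near a blow up solution outside the equivariant class. We give one here.

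\subsection{Statement of the result}

Let $\cX$ be the set of data $(A,E)$ on $\R^4$ such that $A$ and all its derivatives are bounded, $F_A,E\in H^\infty$, and $D_jE_j=0$. We give $\cX$ the distance $\|A-A'\|_{H^4}+\|E-E'\|_{H^3}$.

In Section \ref{sec:dec} we attach gauge invariant parameters to a field close to an instanton: a scale $\lambda$, a center $x$, a velocity $v$, and a speed $b>0$ in the directions of dilation and rotation. During the collapse $b\simeq-\lambda_t$. The open set $\cU=\cU(K,\eta)\subset\cX$ of Definition \ref{def:U} consists of slowly shrinking instantons of energy less than $m_0+\eta^2$, carrying radiation of scale invariant $\dot H^2$ size less than $Kb^2$.

\begin{theorem}[Blow up and rebound without symmetry]\label{thm}
There are universal constants $c,C>0$ such that, for $K$ large and $0<\eta<\eta_0(K)$, the set $\cU$ contains a nonempty relatively closed set $\cM$ with the following properties.

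\smallskip\noindent
{\rm (i)} \emph{Codimension three.} Near each point of $\cM$ there is a smooth chart $(\alpha,\beta)\in\R^3\times\mathcal Y$ of $\cX$, with $\mathcal Y$ a normed space, in which $\cM$ is the graph $\alpha=\varphi(\beta)$ of a Lipschitz function.

\smallskip\noindent
{\rm (ii)} \emph{Blow up on $\cM$.} A solution with data in $\cM$ blows up at a finite time $T_*$. As $t\to T_*$, we have $x(t)\to x_*$, $v(t)\to v_*$ and
\begin{equation}\label{bounds}
\frac{T_*-t}{|\log(T_*-t)|^{4}}\lesssim\lambda(t)=o(T_*-t).
\end{equation}
In the Lorentz frame of velocity $v(t)$, centered at $x(t)$ and rescaled by $\lambda(t)$, the curvature converges in $L^2_{loc}$, modulo gauge, to that of $Q$. The energy in $\{|x-x_*|\le T_*-t\}$ tends to $m_0(1-|v_*|^2)^{-1/2}$.

\smallskip\noindent
{\rm (iii)} \emph{Rebound off $\cM$.} For data in $\cU\setminus\cM$ there are times $0<t_e<t_r$ such that the solution is smooth on $[0,t_r]$ and
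\[
\min_{[0,t_r]}\lambda\ge C^{-1}\lambda(t_e),\qquad \lambda(t_r)\ge b(t_e)^{-c}\lambda(t_e).
\]
If the data tend to a point of $\cM$ with blow up time $T_*$, then $t_e\to T_*$, $\lambda(t_e)\to0$ and $b(t_e)\to0$.

\smallskip\noindent
{\rm (iv)} \emph{Instability of equivariant blow up.} For $K$ large, $\cM$ contains those Yang--Mills data of \cite[Definition 5.1]{RR} which lie in $\cX$ and whose parameter $b_0$ is small enough. Each of them is therefore a limit of smooth data for which {\rm (iii)} holds.
\end{theorem}

\noindent{\it Comments on the result}

\smallskip
{\it 1. Absence of symmetry.} The function $\varphi$ is defined on a full neighborhood in $\mathcal Y$. Any small perturbation of the connection can be compensated by adjusting three parameters in the electric field, so (ii) produces blow up solutions with no symmetry at all. An explicit point of $\cM$ is $(Q,b\,\iota_xB_Q)$ for $b>0$ small.

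\smallskip
{\it 2. The gauge group.} The fields of \cite{RR} take values in $so(4)=su(2)\oplus su(2)$. The two components solve \eqref{YM} and are mirror images of each other, and (iv) refers to the component close to $Q$. Perturbing both by mirror images gives the same instability for $SO(4)$.

\smallskip
{\it 3. Why three.} In the moduli space approximation \cite{Ma}, the scale and the gauge orientation of the instanton form a quaternion $\zeta$, with $|\zeta|=\lambda$, which moves along a straight line; see for instance \cite{AS}. A line in $\R^4$ meets the origin under three conditions. This is only a heuristic. Rigorous versions of the approximation, such as \cite{St} for monopoles, stay away from concentration, and \eqref{rate} shows that radiation changes the motion. What we prove is that the count persists through infinitely many scales.

\smallskip
{\it 4. What is not proved.} We obtain \eqref{bounds} on $\cM$, and not the sharp law \eqref{rate}. We do not follow the solution after $t_r$, so a later collapse is not excluded. We make no claim about data outside $\cU$, or about wave maps.

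\subsection{Notations}

Latin indices run from $1$ to $4$, and $|B|^2=\sum_{j<k}|B_{jk}|^2$. We write $B^\pm$ for the self-dual and anti-self-dual parts of $B$, and $(\iota_XF)_\nu=X^\mu F_{\mu\nu}$. The instanton $Q$ is anti-self-dual, centered at $0$ and of scale $1$. Its energy density is $m=\frac12|B_Q|^2=\mathrm{const}\,(1+|y|^2)^{-4}$, and $m_0=\int m$, $m_2=\int|y|^2m$. We identify $\R^4$ with the quaternions $\HH$, in such a way that left multiplications by imaginary quaternions correspond to self-dual forms. A dot is the Euclidean product.

We set $r=|y|$ and $\la r\ra=(1+r^2)^{1/2}$. The norm $\|\cdot\|$ is that of $L^2(dy)$, and $\|\cdot\|_\rho$ is the $L^2$ norm on $\{\rho\le\la r\ra\le2\rho\}$. Sums over $\rho\ge1$ are dyadic. The cut-off $\chi$ is smooth, radial and nonincreasing, with $\chi=1$ for $r\le1$ and $\chi=0$ for $r\ge2$, and $\chi_R=\chi(\cdot/R)$. By Kato's inequality, any metric connection $\nabla$ on $\R^4$ satisfies
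\[
\|\phi/r\|+\|\phi\|_{L^4}\lesssim\|\nabla\phi\|
\]
for decaying $\phi$. We use this without comment.

The constants are chosen in the order $C_*,\e_1,K,K',\eta$, and the first two are universal. The symbol $o(1)$ denotes a quantity which tends to zero uniformly as $\eta\to0$, except in limits $t\to T_*$. The letter $\delta$ always denotes a first variation.

\subsection{Strategy of the proof}

\noindent{\bf Step 1} Moving frames. We never subtract a profile from the solution. The parameters are read off from the curvature, and we work in the rest frame of the instanton. In that frame, $E$ and $B^-$ solve elliptic equations whose sources are derivatives of $W=B^+$. This determines $E$ to leading order and gives decay in space. The motion of the parameters then follows from localized momentum, angular momentum and virial identities.

\smallskip
\noindent{\bf Step 2} The $H^2$ bound. The field $W$ solves a covariant wave equation with no zero modes. It is a nonlinear version of the conjugated unknown of \cite{RS,RR}; see \cite{KKO} for a related conjugation. The energy identity for $W$ contains a term of critical size. In \cite{RR} this term has a good sign, which we do not have. However, it is a compact quadratic form, and the instanton needs a long time $1/b$ to change its scale. The RAGE theorem therefore makes it small on average.

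\smallskip
\noindent{\bf Step 3} The invariant cone. The same averaging applies to the linearized equation at the energy level. When the scale is halved, the variation of the normalized angular momentum $\ell\in\R^3$ doubles, while the other components are essentially neutral. This gives an invariant cone, and a graph transform in the manner of Hadamard produces $\cM$.

\smallskip
Section \ref{sec:str} records the algebraic structure. Sections \ref{sec:dec}, \ref{sec:H2} and \ref{sec:lin} carry out the three steps, and Section \ref{sec:proof} proves the theorem. The Appendix contains two linear estimates.

\section{The instanton and the self-dual structure}\label{sec:str}

\subsection{The Cauchy problem}

In the temporal gauge, $(A-A(0),E,B)$ solves the semilinear symmetric hyperbolic system
\[
\pa_tA=E,\qquad\pa_tE=-d_A^*B,\qquad\pa_tB=d_AE,
\]
which propagates the constraints $B=F_A$ and $d_A^*E=0$. Hence \eqref{YM} is locally well posed in $\cX$, with smooth dependence on the data.

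The solution continues as long as $\|DF\|_{L^2}$ stays bounded. Indeed, $D^\mu D_\mu F$ is quadratic in $F$, so the energy $e_k\simeq\|D^{k+1}F\|_{L^2}$ satisfies
\[
\tfrac d{dt}e_k\lesssim\sum_{i+j=k}\|D^iF\|_{L^4}\|D^jF\|_{L^4}\lesssim\sum_{i+j=k}e_ie_j .
\]
For $k\ge1$ this is linear in $e_k$. All covariant derivatives of $F$ thus stay bounded in $L^2\cap L^\infty$. Ordinary derivatives follow by induction from $A=A(0)+\int E\,dt$.

\subsection{Frames}

A \emph{frame} $(\lambda,x,v)$ at time $t$ is the system of Lorentz coordinates $(y^0,y)$ with origin $(t,x)$ and unit of length $\lambda$, obtained by the boost of small velocity $v$. From now on all components refer to a frame. We set $W=B^+$ and $h=\frac12|E|^2+|W|^2$. With $d$ and $d^*$ built from $D_1,\dots,D_4$, equation \eqref{YM} and the Bianchi identity read
\begin{equation}\label{first}
D_0E=-2d^*W,\qquad D_0B=dE,\qquad d^*E=0,\qquad d^*B^-=d^*W .
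\end{equation}
It follows that $\pa_0h=\pa_kJ_k$, with $J$ bilinear in $(E,W)$. Let $\Box=D_0^2-D_jD_j$. The Weitzenb\"ock formula on self-dual forms involves only $W$, so
\begin{equation}\label{Weq}
\Box W=S+O(|W|^2),\qquad S=(2[E_j,E_k])^+ .
\end{equation}
The conserved stress tensor satisfies
\begin{equation}\label{T}
T_{0j}=\la E,\iota_jB\ra,\qquad T_{jj}=|E|^2,
\end{equation}
and $T_{jk}$ is the sum of a quadratic expression in $E$ and a bilinear expression in $(B^-,W)$.

We always integrate over the original slices $t=\mathrm{const}$. These are the level sets of $s=y^0+v\cdot y$, and we use $(s,y)$ as coordinates. Then $D_0$ is the covariant $s$-derivative, and
\[
\nabla_j=D_j-v_jD_0
\]
is tangent to the slices. We have $[D_0,\nabla_j]=\mathrm{ad}\,E_j$, and the slice connection $\nabla$ has curvature $B+O(|v||E|)$. Moreover
\begin{equation}\label{box}
\Box=(1-|v|^2)D_0^2-2v\cdot\nabla D_0+\nabla^*\nabla+O(|E|).
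\end{equation}

Suppose two frames differ only in their velocities, by an amount $\theta$. Then there is $w\in\R^4$ with $|w|\simeq\theta$ such that
\begin{equation}\label{boost}
E'=E+\iota_wB+O(\theta|E|+\theta^2|F|),\qquad W'=W+O(\theta|W|+\theta|E|+\theta^2|F|).
\end{equation}
The errors are linear in $F$ with constant coefficients, so \eqref{boost} may be differentiated.

\subsection{The linearized operator}

For a $1$-form $a$ on a slice let $\cD a=(-\nabla_ja_j,\sqrt2(\nabla\wedge a)^+)$. For a space-time $1$-form let $\DD a=(\nabla a_0,\cD a)$, where $\cD$ acts on the spatial components. The operator $\cD^*\cD$ is the sum of $\nabla^*\nabla$ and the action of twice the anti-self-dual part of the slice curvature.

A \emph{linearized field} is a smooth, $H^\infty$-valued solution of
\[
\LL a_\nu:=\Box a_\nu+2[F_{\mu\nu},a^\mu]=0,\qquad D^\mu a_\mu=0 .
\]
This is the linearization of \eqref{YM} in the background Lorenz gauge. It induces the variation $\delta F=D\wedge a$. For each constant vector $\xi$, the form $\iota_\xi F$ is a linearized field, and it represents the translation by $\xi$. By \eqref{box},
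\begin{equation}\label{L}
\LL a=(1-|v|^2)D_0^2a-2v\cdot\nabla D_0a+\DD^*\DD a+Va,\qquad|V|\lesssim|E|+|W| .
\end{equation}

Let $\kk$ be the $8$-dimensional space of vector fields $X(y)=X_0+X_1y$ with $X_0,X_1\in\HH$. These are conformal fields whose rotational part is self-dual. Hence $\cD_Q\,\iota_XB_Q=0$, and
\begin{equation}\label{gram}
\la\iota_XB_Q,\iota_YB_Q\ra=m\,X\cdot Y .
\end{equation}
The $L^2$ kernel of $\cD_Q$ has dimension $8$ \cite{AHS,BCGW}, so it equals $\{\iota_XB_Q:X\in\kk\}$. The $\dot H^1$ kernel is the same: apply Lemma \ref{lem:weight} outside a large ball and let $\rho\to\infty$.

\section{Decomposition of the flow}\label{sec:dec}

We consider only solutions which satisfy, in the original coordinates, the two conserved conditions
\begin{equation}\label{small}
\tfrac12\int(|E|^2+|B|^2)<m_0+\eta^2,\qquad\int h<\eta^2 .
\end{equation}
A \emph{state} is such a solution at a given time.

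\subsection{Adapted frames}

A frame is \emph{adapted} to a state if $|v|<\eta^{1/2}$, $\|DF\|<C_*$ and
\begin{equation}\label{mod}
\int\chi|B|^2=\int\chi|B_Q|^2,\qquad\int\chi\,y\,|B|^2=0,\qquad\int\chi\,T_{0j}=0 .
\end{equation}
For a $1$-form $a$ we define $\kappa(a)=\kappa_0+\kappa_1y\in\kk$ from the spatial components by
\[
\int\chi\,\la a-\iota_{\kappa(a)}B,\iota_XB\ra=0\quad\text{for all }X\in\kk .
\]
The next lemma and \eqref{gram} show that this makes sense.

\begin{lemma}[Orbital stability]\label{lem:orb}
Take states with $\eta\to0$, written in adapted frames. After extraction and gauge transformations, the slice connections converge to $Q$ weakly in $W^{1,4}_{loc}$, $B\to B_Q$ in $L^2_{loc}$, and $\|\,|F|-|B_Q|\,\|\to0$.

For small $\eta$, the adapted frame is unique and depends smoothly on the state. It satisfies $|v|+\|E\|\lesssim\eta$, and
\begin{equation}\label{coer}
\|\nabla a\|\lesssim\|\cD a\|+|\kappa(a)| .
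\end{equation}
\end{lemma}

\begin{proof}
By \eqref{small} and \eqref{boost}, $\|E\|+\|W\|\to0$ and $\limsup\frac12\|B\|^2\le m_0$. The curvature is bounded in $L^4$, so Uhlenbeck's theorem \cite{U1} gives a weak limit. The bound on $DF$ gives strong convergence of $B$ in $L^2_{loc}$. The limit is anti-self-dual and has energy at most $m_0$. It is not flat, by \eqref{mod}. By \cite{U2,AHS} it is a rescaled translate of $Q$, and so no energy escapes to infinity. Since $m$ is radially decreasing, the second condition in \eqref{mod} forces the center to be $0$. The first then forces the scale to be $1$.

At the limit, the Jacobian of \eqref{mod} with respect to $(\lambda,x,v)$ is block diagonal and invertible. For the last block use \eqref{boost} and \eqref{gram}. Two adapted frames differ by $o(1)$, so the implicit function theorem gives uniqueness and smoothness. Comparing with the original coordinates through \eqref{boost}, the third condition gives $|v|\lesssim\eta$. Hence $\|E\|\lesssim\eta$.

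If \eqref{coer} fails, take a sequence with $\|\nabla a\|=1$ and right hand side tending to $0$. A weak limit lies in $\ker\cD_Q$ and has $\kappa=0$, so it vanishes. Then $\int|F||a|^2\to0$, which contradicts $\|\nabla a\|^2=\|\cD a\|^2+O(\int|F||a|^2)$.
\end{proof}

In the adapted frame we set
\[
p=\kappa_1(E)\in\HH,\qquad b=|p|,\qquad R=b^{-3/4},\qquad\nu^2=(1-|v|^2)\|D_0W\|^2+\|\nabla W\|^2 .
\]
Then $b\lesssim\eta$, $\kappa_0(E)=o(b)$ and $\nu\simeq\|DW\|$. A state is \emph{slow} if it has an adapted frame, $b>0$ and $\nu\le b^{15/8}$.

\begin{lemma}[Elliptic bounds]\label{lem:ell}
A slow state satisfies $\|DE\|\lesssim b$ and $\|DF\|\le C_*/2$, provided the universal constant $C_*$ is large. For $\rho\ge1$,
\begin{align}
\|DE\|_{L^2(r>\rho)}+\|E/r\|_{L^2(r>\rho)}+\|E\|_{L^4(r>\rho)}&\lesssim b\rho^{-5/3}+\nu,\label{decE}\\
\|DF\|_{L^2(r>\rho)}+\|F/r\|_{L^2(r>\rho)}&\lesssim\rho^{-8/3}+b\rho^{-5/3}+\nu .\label{decF}
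\end{align}
Consequently, for $1\le\rho\lesssim R$,
\begin{equation}\label{shell}
\|F\|_\rho+\rho\|DF\|_\rho\lesssim\rho^{-3/2},\qquad\|(E,W)\|_\rho+\rho\|D(E,W)\|_\rho\lesssim b\rho^{-1/6}.
\end{equation}
Along the sequences of Lemma \ref{lem:orb}, $b^{-1}(E-\iota_{\kappa(E)}B_Q)\to0$ in $H^1_{loc}$. For any $\phi$,
\begin{equation}\label{Ephi}
\|\,|E|\,\phi\|\lesssim b\|\la r\ra^{-3}\phi\|+o(b)\|\nabla\phi\| .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{first},
\[
|\cD E|+|D_0E|\lesssim|DW|,\qquad|\nabla_jB^-_{jk}|+|D_0B|\lesssim|DW|+|DE| .
\]
So \eqref{coer} gives $\|DE\|\lesssim b$. The Bochner formula gives $\|\nabla B^-\|^2\lesssim b^2+\int|F|^3$, and $\int|F|^3\to\int|B_Q|^3$ by interpolation. This bounds $\|DF\|$ by a constant independent of $C_*$.

Fix a universal $M$ such that $\|F\|_{L^2(r>M)}$ is small. Lemma \ref{lem:weight} applied to $(1-\chi_M)E$ gives
\[
\|\min(r,\rho)^{5/3}DE\|\lesssim b+\rho^{5/3}\nu,
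\]
together with the corresponding Hardy and $L^4$ bounds. This proves \eqref{decE}. Applied to $(1-\chi_M)B^-$, the lemma bounds the norms with weight $\min(r,\rho)^{8/3}$ by $C(1+\rho b+\rho^{8/3}\nu)$. This proves \eqref{decF}. For $\rho\lesssim R$ we have $\rho\nu\lesssim\min(\rho^{-3/2},b\rho^{-1/6})$, and \eqref{shell} follows.

Finally, $E/b$ is bounded in $H^1_{loc}$, $\cD(E/b)\to0$ in $L^2$, and the connections converge in $L^4_{loc}$. By interior elliptic regularity, $E/b$ converges strongly in $H^1_{loc}$ along a subsequence. The limit lies in $\ker\cD_Q$ and is identified by $\kappa$. With \eqref{decE}, this shows that $|E|\le Cb\la r\ra^{-3}$ up to an error $o(b)$ in $L^4$, which gives \eqref{Ephi}.
\end{proof}

We also use frames which are kept fixed while the solution evolves. A frame is \emph{comparable} to a slow state if, in its coordinates, the adapted frame has scale $\lambda\in[\frac15,2]$ and center $|\bar y|\le1$, and the two velocities differ by $\theta\le2b$. We then allow any $R\simeq b^{-3/4}$. By \eqref{boost},
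\begin{equation}\label{nuchange}
\nu_{\rm adapted}=\lambda(1+O(\theta))\,\nu+O(\theta b).
\end{equation}
The bound \eqref{coer} and the conclusions of Lemma \ref{lem:ell}, apart from the value of $C_*$, remain true in comparable frames. One replaces $Q$ by its rescaled translate, whose density we call $m_{\lambda,\bar y}$, and $\nu$ by $\nu+b^2$. The field $Y=\kappa(E)$ is then
\begin{equation}\label{Y}
Y(y)=w+\lambda^{-1}p\,(y-\bar y)+o(b),\qquad|w|\simeq\theta .
\end{equation}

\subsection{Approximate zero modes and local momenta}

For $X\in\kk$ let $Z_X=\iota_{\chi_RX}F$, a space-time $1$-form. Then $\kappa(Z_X)=X$, and for $|X|\lesssim1$
\begin{equation}\label{Z}
\|Z_X\|_\rho\lesssim\rho^{-1/2},\quad\|\nabla Z_X\|\lesssim1,\quad\|D_0Z_X\|+\|\DD Z_X\|\lesssim b,\quad\|\LL Z_X\|\lesssim\nu+b^2 .
\end{equation}

The first three bounds follow from \eqref{shell}. For $\cD Z_X$ one uses the Bianchi identity $D\wedge\iota_XF=\mathcal L_XF$, where $\mathcal L$ is the covariant Lie derivative. Since $X$ is conformal with self-dual rotational part, this identity and \eqref{first} give
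\[
|\cD Z_X|\lesssim|W|+\la r\ra(|DW|+|DE|)+|F|\mathbf 1_{r\simeq R}.
\]

For the last bound, recall that $\LL(\iota_\xi F)=0$ for constant $\xi$. With $\widetilde X=\chi_RX$ we thus have
\[
(\LL Z_X)_\nu=-2\pa_k\widetilde X^jD_kF_{j\nu}-(\Delta\widetilde X^j)F_{j\nu}.
\]
Where $\chi_R=1$, the matrix $\pa_kX^j$ is a multiple of the identity plus a self-dual form $\Omega$. The first part contributes a multiple of $D_jF_{j\nu}=D_0F_{0\nu}$. By the Bianchi identity, the second contributes a multiple of $D_\nu(\Omega\cdot W)$. Both are $O(|DW|)$. In the region $r\simeq R$ we use \eqref{decF} and $R^{-8/3}\simeq b^2$.

Next define $P,q\in\HH$ by
\[
\cP(X)=\int\chi_RX^j(T_{0j}-v_kT_{kj})\,dy=X_0\cdot P+X_1\cdot q .
\]
Thus $P$ is a local momentum, $\re q$ a virial and $\im q$ an angular momentum. By \eqref{T} and \eqref{shell},
\begin{equation}\label{Tshell}
\int_{\la r\ra\simeq\rho}(|T_{0j}|+|T_{jk}|)\lesssim b\rho^{-5/3}\qquad(\rho\lesssim R).
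\end{equation}
The tails of the integrals below are therefore uniformly small, and Lemma \ref{lem:ell} gives
\begin{equation}\label{Pval}
\cP(X)=\int m_{\lambda,\bar y}\,X\cdot Y+o(b),\qquad\int\chi_R|E|^2=\int m_{\lambda,\bar y}|Y|^2+o(b^2).
\end{equation}
With the frame and $R$ fixed, the conservation law $\pa_0T_{0j}=\pa_kT_{kj}$ gives
\begin{equation}\label{Pdot}
\frac{d}{ds}\cP(X)=-\int\pa_k(\chi_RX^j)T_{kj}=-\re X_1\int\chi_R|E|^2+O(b^{9/4}).
\end{equation}
In the adapted frame, $P=o(b)$ and $q=m_2p+o(b)$. There we define
\[
\ell=\frac{\im q}{|q|}=\frac{\im p}b+o(1)\in\R^3 .
\]

\begin{definition}[The set of initial data]\label{def:U}
A state is \emph{collapsing} if it has an adapted frame and
\[
\re p>0,\qquad\nu\le Kb^2,\qquad|\ell|\le\e_1 .
\]
The set $\cU$ consists of the data in $\cX$ which satisfy \eqref{small} and are collapsing, with strict inequalities.
\end{definition}

By Lemma \ref{lem:orb}, $\cU$ is open.

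\subsection{Decomposition of linearized fields}

Let $a$ be a linearized field around a slow state, in a comparable frame. Put $\kappa=\kappa(a)$ and
\[
N^2=(1-|v|^2)\|D_0a\|^2+\|\DD a\|^2,\qquad\tN=N+b|\kappa| .
\]
We decompose
\begin{equation}\label{split}
a=Z_\kappa+a^\flat,\qquad D_0a=D_0Z_\kappa+e,\qquad n^2=(1-|v|^2)\|e\|^2+\|\DD a^\flat\|^2,
\end{equation}
where $\kappa$ is not differentiated in $D_0Z_\kappa$. By \eqref{Z} and \eqref{coer}, $|n-N|\lesssim b|\kappa|$ and $\|\nabla a^\flat\|\lesssim n$. Let $\mu=\mu_0+\mu_1y\in\kk$ be such that $e-Z_\mu$ is orthogonal in $L^2$ to every $Z_X$.

The variations $\delta P$ and $\delta q$ below are taken with the frame and $R$ fixed. The variations $\delta\lambda$, $\delta x$ and $\delta\ell$ are the total variations of these functions of the state.

\begin{lemma}[Variation of the parameters]\label{lem:var}
In a comparable frame with $\bar y=o(1)$ and $\theta=o(b)$,
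\begin{align}
\delta P&=m_0\mu_0+o(\tN),\qquad\delta q=m_2\lambda^2\mu_1-2(\re\kappa_1)q+[q,\kappa_1]+o(\tN),\label{dP}\\
\frac d{ds}\delta P&=o(b\tN),\qquad\frac d{ds}\delta q=-2\,q\cdot\mu_1+2(\re\kappa_1)\frac{|q|^2}{m_2\lambda^2}+o(b\tN).\label{dPdot}
\end{align}
In the adapted frame,
\begin{align}
(\delta\log\lambda,\ \delta x/\lambda)&=-(\re\kappa_1,\ \kappa_0)+o(|\kappa|)+O(\tN),\label{dlam}\\
\delta\ell&=\frac{\im\delta q}{|q|}-\frac{q\cdot\delta q}{|q|^2}\,\ell+o(\tN/b).\label{dell}
\end{align}
\end{lemma}

\begin{proof}
\step1{Bounds}
We have $\delta F=\mathcal L_{\chi_R\kappa}F+f$, with $\|f\|\lesssim n$ and $f_{0k}=e_k-\nabla_ka^\flat_0-v_ke_0$. By \eqref{shell},
\[
\|(\delta E,\delta W)\|\lesssim\tN,\qquad\|\delta F\|_\rho\lesssim n+|\kappa|\rho^{-3/2}.
\]
Since $b\rho^{-1/6}\lesssim\rho^{-3/2}$ for $\rho\lesssim R$, the structure of the stress tensor gives
\begin{equation}\label{dT}
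\int_{\la r\ra\simeq\rho}(|\delta T_{0j}|+|\delta T_{jk}|)\lesssim\rho^{-3/2}\tN,\qquad\int_{r\lesssim R}\la r\ra|\delta T_{\mu\nu}|\lesssim\tN+|\kappa| .
\end{equation}

\step2{The momenta}
Normalize $\tN=1$ and take a sequence with $\eta\to0$. By \eqref{dT}, the tails in $\delta\cP(X)$ are uniformly small, and the terms with a factor $v$ tend to zero. We may therefore pass to the limit, with $B=B_Q$ and $E/b=\iota_{Y/b}B_Q$.

The term $\la E,\iota_Xf\ra$ tends to zero. The term $\la\nabla a_0^\flat,\iota_XB\ra$ contributes nothing, because $\iota_XB_Q$ is divergence free and belongs to $L^2$. The term $e$ contributes $\int m_{\lambda,0}\,X\cdot\mu$. For the Lie derivative we use
\[
\int\big(\la\mathcal L_\kappa\phi,\phi'\ra+\la\phi,\mathcal L_\kappa\phi'\ra\big)=-2\re\kappa_1\int\la\phi,\phi'\ra,\qquad\iota_X\mathcal L_\kappa=\mathcal L_\kappa\iota_X-\iota_{[\kappa,X]},
\]
where the first identity holds for $1$-forms. It contributes $-2(\re\kappa_1)\cP(X)-\cP([\kappa,X])$. Since $P=o(b)$, this proves \eqref{dP}.

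The same computation, with $Y_1=q/(m_2\lambda^2)+o(b)$, gives
\[
\delta\int\chi_R|E|^2=2\,q\cdot\mu_1-2(\re\kappa_1)\frac{|q|^2}{m_2\lambda^2}+o(b\tN).
\]
Now linearize the exact identity in \eqref{Pdot}. By \eqref{dT} the boundary term is $O(R^{-3/2}\tN)=O(b^{9/8}\tN)$. This proves \eqref{dPdot}.

\step3{The frame}
On the support of $\chi$, the variation of $|B|^2dy$ is $\mathcal L_\kappa(|B|^2dy)+O(\tN)$ in $L^1$, and the variation of $T_{0j}$ is $O(\tN)$. The derivative of the third condition in \eqref{mod} with respect to $(\lambda,x)$ is $O(b)$. Linearizing \eqref{mod} therefore gives \eqref{dlam}, and $|\delta v|+|\delta b|\lesssim\tN$.

It remains to see how $q$ depends on the frame and on $R$. By \eqref{Tshell} and $P=o(b)$, its derivatives with respect to $x/\lambda$ and $\log R$ are $o(b)$. Its derivative in $v$ is the integral of $T_{\mu\nu}$ against odd test functions of size $\la r\ra$. This is $o(1)$, because the tails are small by \eqref{shell} and the stress tensor of $Q$ is even. A change of $\lambda$ multiplies $q$ by a scalar and changes $R$. The scalar does not affect $\ell$, and \eqref{dell} follows.
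\end{proof}

We apply this to translations, in the adapted frame. The field $\iota_0F=(0,E)$ has $\kappa=\kappa(E)$ and $N\lesssim\nu$. So \eqref{dlam} yields
\begin{equation}\label{modeq}
\lambda_t=-\re p+o(b),\qquad x_t=v+o(b).
\end{equation}
For $\iota_0F$ we have $\delta\cP=d\cP/ds$. For $\iota_jF$ we have $\delta T=\pa_jT$, and we integrate by parts using \eqref{Tshell} and $P=o(b)$. With $\mathbf e_j$ the standard basis, this gives
\begin{equation}\label{transl}
\begin{aligned}
b^{-1}\iota_0F:&\quad\kappa=(p/b)\,y+o(1),&&\delta P=o(b),&&\delta q=-m_2b+o(b),&&N\lesssim\nu/b,\\
\iota_jF:&\quad\kappa=\mathbf e_j,&&\delta P=o(b),&&\delta q=o(b),&&N\lesssim b .
\end{aligned}
\end{equation}

\section{The $H^2$ bound and the motion of the instanton}\label{sec:H2}

\begin{proposition}[Nonlinear evolution over one scale]\label{prop:nl}
Suppose that the state at time $t_0$ is slow, with parameters $p,b,\nu$, and that $\nu\le b^{19/10}$. Fix its adapted frame, and put $\hat p=p/b$ and $\sigma=bs$. Then the solution exists and is slow for $0\le\sigma\le\frac34$, and the fixed frame is comparable to it. In this frame
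\begin{equation}\label{motion}
\lambda(s)=|1-\sigma\hat p|+o(1),\quad\bar y=o(1),\quad\theta=o(b),\quad q(s)=m_2b(\hat p-\sigma)+o(b).
\end{equation}
For a universal constant $C_0$, the adapted parameters satisfy
\begin{equation}\label{newpar}
p(s)=b\,\frac{\hat p-\sigma}{|\hat p-\sigma|}+o(b),\qquad\nu_{\rm adapted}(s)\le\lambda(s)\Big(\frac65\,\nu+C_0b^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
We argue by continuity. Assume that on an initial interval the state is slow, the fixed frame is comparable, and $b(s)\in[b/2,2b]$. The conclusions improve these assumptions strictly. Lemmas \ref{lem:orb} and \ref{lem:ell} improve the inequalities which define adapted frames, and the bound on $DF$ continues the solution. It therefore suffices to prove \eqref{motion} and \eqref{newpar} on this interval.

\step1{The parameters}
By \eqref{Pdot}, $P(s)=o(b)$. Then \eqref{Pval} and \eqref{Y} give $w=o(b)$, that is $\theta=o(b)$. By \eqref{modeq} the center moves with speed $o(b)$ in the fixed frame, so $\bar y=o(1)$. Now \eqref{Pval}, \eqref{Pdot} and \eqref{modeq} give $q=m_2\lambda\,p(s)+o(b)$ and
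\[
\frac{dq}{ds}=-\frac{|q|^2}{m_2\lambda^2}+o(b^2),\qquad\frac{d\lambda^2}{ds}=-\frac{2\re q}{m_2}+o(b).
\]
Without the errors, the solution is $q=m_2b(\hat p-\sigma)$, $\lambda=|1-\sigma\hat p|\in[\frac14,\frac74]$. Gronwall's inequality in the variable $\sigma$ proves \eqref{motion} and the formula for $p(s)$.

\step2{The energy identity}
In this step and the next, $\nu(s)$ is computed in the fixed frame, and $\nu_*(s)=\sup_{[0,s]}\nu$. By \eqref{Weq} and \eqref{box},
\[
\frac12\frac{d\nu^2}{ds}=\int\la S,D_0W\ra+O\big(\nu\|\,|E|W\|+\nu^3\big).
\]
By \eqref{decE}, $\|(1-\chi_R)S\|\lesssim(b^2+\nu)^2$. For the remaining part we write
\[
\int\chi_R\la S,D_0W\ra=\frac d{ds}\int\chi_R\la S,W\ra-\int\chi_R\la D_0S,W\ra .
\]
By \eqref{first}, $|D_0S|\lesssim|E||DW|$, so the last integral is $O(\nu\|\,|E|W\|)$. Moreover
\[
\Big|\int\chi_R\la S,W\ra\Big|\lesssim\sum_{\rho\lesssim R}\|E\|_\rho\|E\|_{L^4}\|W\|_{L^4}\lesssim b^2\nu .
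\]
We integrate over a time at most $1/b$, and use \eqref{Ephi} and $\nu=o(b)$. This gives
\begin{equation}\label{nuineq}
\nu_*^2\le\nu(0)^2+Cb^2\nu_*+o(1)\nu_*^2+Cb\,\nu_*\int_0^s\|\la r\ra^{-3}W\|\,ds' .
\end{equation}

\step3{Averaging}
Apply the scalar case of Lemma \ref{lem:rage} to the components of $W$. The source has norm $O(b^2)$. Cut $[0,s]$ into intervals of length $L$. The last, incomplete one contributes $O(bL\nu_*)$ to the left hand side below. We obtain
\[
b\int_0^s\|\la r\ra^{-3}W\|\,ds'\le(\e+o(1))\nu_*+C_\e b^2 .
\]
For a small universal $\e$, \eqref{nuineq} becomes $\nu_*\le\frac{11}{10}\nu(0)+Cb^2$. Now \eqref{nuchange} gives \eqref{newpar}. In particular $\nu_{\rm adapted}\lesssim b^{19/10}\ll b^{15/8}$.
\end{proof}

From now on $K\ge5C_0$. Suppose that the state at time $t_0$ is collapsing, so that $\hat p=1+O(\e_1)$. By \eqref{modeq} and Proposition \ref{prop:nl}, $\lambda$ decreases until a time $t_1$ at which $\lambda(t_1)=\lambda(t_0)/2$. This \emph{halving time} corresponds to $\sigma=\frac12+O(\e_1)$, and it depends smoothly on the data. We have $\nu\lesssim Kb^2$ on $[t_0,t_1]$. At $t_1$ we have $\re p>0$, $\nu<Kb^2$, and
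\begin{equation}\label{half}
b(t_1)=(1+o(1))\,b(t_0),\qquad\ell(t_1)=2\ell(t_0)+o(1).
\end{equation}

\section{The linearized flow and the invariant cone}\label{sec:lin}

For a linearized field $a$ we set
\[
z=\frac{\delta q}{m_2b},\qquad\pi=\frac{\delta P}{m_0b},\qquad\omega=\im z .
\]
We say that $a\in\cC(t)$ if, in the adapted frame at time $t$, we have $\omega\ne0$ and
\begin{equation}\label{cone}
|\kappa_0|+|\re\kappa_1|\le\e_1|\omega|,\quad|\im\kappa_1|\le2|\omega|,\quad|\pi|+|\re z|\le|\omega|,\quad N\le K'b|\omega| .
\end{equation}

\begin{proposition}[Invariance of the cone]\label{prop:cone}
Let $\e_1$ be small and $K'=K'(K)$ large. Suppose that the state at $t_0$ is collapsing, with halving time $t_1$, and let $a\in\cC(t_0)$. There is a unique $\xi\in\R^{1+4}$ such that $a'=a+\iota_\xi F$ satisfies
\[
\delta x[a'](t_1)=0,\qquad\delta\log\lambda[a'](t_1)=\delta\log\lambda[a](t_0).
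\]
Moreover $a'\in\cC(t_1)$, $\delta\ell[a](t_0)\ne0$, and
\begin{equation}\label{double}
\big|\delta\ell[a'](t_1)-2\,\delta\ell[a](t_0)\big|\le\tfrac14\big|\delta\ell[a](t_0)\big| .
\end{equation}
\end{proposition}

\begin{proof}
Normalize $|\omega(t_0)|=1$, and fix the adapted frame at $t_0$. The constants in $O(\e_1)$ below are universal.

\step1{The energy estimate}
By \eqref{L} and \eqref{split},
\begin{equation}\label{flat}
D_0a^\flat=e-Z_{\dot\kappa},\qquad(1-|v|^2)D_0e-2v\cdot\nabla e+\DD^*\DD a^\flat=f,
\end{equation}
where $\dot\kappa=d\kappa/ds$ and
\[
f=-Va^\flat-(1-|v|^2)D_0Z_{\dot\kappa}-\LL Z_\kappa .
\]
Differentiating $\kappa(a^\flat)=0$ gives $\dot\kappa=\kappa(e)+O(bn)=O(n)$. We now multiply the second equation in \eqref{flat} by $e$. Using $[D_0,\DD]=O(|E|)$, \eqref{Z} and \eqref{Ephi}, we find
\begin{equation}\label{ndot}
\|f\|+\Big|\frac{dn}{ds}\Big|\lesssim b\|\la r\ra^{-3}a^\flat\|+b|\dot\kappa|+o(b)\,n+Kb^2|\kappa| .
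\end{equation}
By Gronwall's inequality, $\tN\le C(K,K')\,b$ up to the halving time, and so $\|f\|\le C(K,K')\,b^2$. Lemma \ref{lem:rage}, with $\e$ arbitrary, then gives
\begin{equation}\label{avg}
\int\big(\|\la r\ra^{-3}a^\flat\|+|\dot\kappa-\mu|\big)\,ds=o(1).
\end{equation}
Inserting this in \eqref{ndot}, we obtain
\begin{equation}\label{Ngrow}
N(s)\le N(0)+C\sup|\mu|+CKb\sup|\kappa|+o(b).
\end{equation}

\step2{The finite dimensional system}
Put $\hat q=\hat p-\sigma$ and $\hat\mu=\mu/b$, and let a prime denote $d/d\sigma$. Combine \eqref{dP}, \eqref{dPdot}, \eqref{motion} and \eqref{avg}. Up to errors $o(1)$, with the differential equations read in integrated form, we get
\begin{gather*}
\kappa'=\hat\mu,\qquad\pi=\hat\mu_0,\qquad\pi'=0,\\
z=\lambda^2\hat\mu_1-2(\re\kappa_1)\hat q+[\hat q,\kappa_1],\qquad z'=-2\,\hat q\cdot\hat\mu_1+2\re\kappa_1 .
\end{gather*}
This is a linear system for $(\kappa,\pi,z)$ with bounded coefficients. Hence $|\kappa|+|\hat\mu|\le C$ with $C$ universal, and \eqref{Ngrow} gives
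\begin{equation}\label{Nend}
N(s)\le N(0)+CKb .
\end{equation}

At the cost of errors $O(\e_1)$ we may take $\hat q=\lambda=1-\sigma$ and $\kappa_0(0)=\re\kappa_1(0)=0$. Then $\pi$ and $\im z$ are constant, and $\im\kappa_1'=\omega/\lambda^2$. The function $g=\lambda\re\kappa_1$ satisfies $\re z=\lambda g'-g$ and $g''=0$. In what follows, $\pi,\omega$ and $z_*=\re z(0)$ denote the initial values. At $\sigma=\frac12$ we find, up to $O(\e_1)$,
\begin{equation}\label{end}
\kappa_0=\tfrac12\pi,\qquad\kappa_1=z_*+\im\kappa_1(0)+\omega,\qquad z=\omega .
\end{equation}

\step3{Change of frame}
The adapted frame at $t_1$ has scale $\frac12$, center $o(1)$ and relative velocity $\theta=o(b)$. The rescaling doubles $\kappa_0$ and $\delta q$. It leaves $\kappa_1$, $\delta P$ and $N$ unchanged. We check that the other changes are negligible.

The boost changes $N$ by $O(\theta(\tN+|\kappa|))=o(b)$. By the second bound in \eqref{dT}, it changes $\delta P$ and $\delta q$ by the same amount. The shift of the center changes $\delta q$ by $o(|\delta P|)$. By the first bound in \eqref{dT}, moving the cut-off costs $O(R^{-1/2}\tN)=o(b)$. Finally, $a=Z_\kappa+a^\flat$ with $\|\nabla a^\flat\|=o(1)$, so the new local projection differs from the rescaled $\kappa$ by $o(1)$.

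Thus \eqref{Nend} holds in the new frame, and up to $O(\e_1)$
\[
\kappa_0=\pi,\qquad\kappa_1=z_*+\im\kappa_1(0)+\omega,\qquad z=2\omega,
\]
while $\pi$ is unchanged.

\step4{Conclusion}
By \eqref{dlam} and \eqref{transl}, the conditions on $a'$ determine $\xi$. In the new frame,
\[
a'=a-\big(z_*+O(\e_1)\big)\,b^{-1}\iota_0F-\big(\pi^j+O(\e_1)\big)\,\iota_jF .
\]
By \eqref{transl}, the field $a'$ therefore has, up to $O(\e_1)$,
\[
z=z_*+2\omega,\qquad\im\kappa_1=\im\kappa_1(0)+\omega,\qquad\text{the same }\pi .
\]
It also has $N\le(K'+CK)b$. Finally, \eqref{dlam} and the conditions on $a'$ give $|\kappa_0|+|\re\kappa_1|\le\e_1+o(1)$. The new value of $|\omega|$ is $2+O(\e_1)$. So all four inequalities in \eqref{cone} hold if $K'\ge2CK$ and $\e_1$ is small.

By \eqref{dell}, $\delta\ell[a](t_0)=\omega+O(\e_1)$ and $\delta\ell[a'](t_1)=2\omega+O(\e_1)$. This proves \eqref{double}.
\end{proof}

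\section{Blow up, rebound and the manifold $\cM$}\label{sec:proof}

We now prove Theorem \ref{thm}. For data in $\cU$ put $t_0=0$. As long as the state at $t_j$ is collapsing, let $t_{j+1}$ be its halving time. Write $\lambda_j,b_j,\ell_j$, and so on, for the parameters at $t_j$. The construction stops only when $|\ell_j|>\e_1$. We define
\[
\cM=\{\text{data in }\cU:\ |\ell_j|\le\e_1\text{ for all }j\}.
\]
This set is relatively closed. By \eqref{half}, on $\cM$ we have
\begin{equation}\label{tiny}
\sup_j|\ell_j|=o(1).
\end{equation}

\step1{Almost monotonicity of $b$}
We have $t_{j+1}-t_j\simeq\lambda_j/b_j$, and by \eqref{half} these numbers decrease geometrically. So every later time $t$ covered by the construction satisfies $t-t_j\lesssim\lambda_j/b_j$. We claim that
\begin{equation}\label{mono}
b(t)+|v(t)-v_j|\lesssim Kb_j .
\end{equation}

Work in the adapted frame at $t_j$. The law $\pa_0h=\pa_kJ_k$ with $|J|\lesssim h$ gives finite speed of propagation for $h$. The ball of radius $2\lambda(t)$ about $x(t)$ lies in $\{r\lesssim1/b_j\}$. By \eqref{decE}, the integral of $h$ over this ball at time $t$ is at most
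\[
C\int_{r\lesssim1/b_j}h(t_j)\lesssim\sum_{\rho\lesssim1/b_j}(b_j\rho^{-2/3}+\rho\nu_j)^2\lesssim K^2b_j^2 .
\]
By \eqref{boost} and \eqref{gram}, the same integral is at least $c\,(b(t)^2+|v(t)-v_j|^2)$. This proves \eqref{mono}.

\step2{Blow up on $\cM$}
The times $t_j$ converge to some $T_*<\infty$, and $T_*-t\simeq\lambda(t)/b(t)$. Since $\|F(t)\|_{L^4}\simeq1/\lambda(t)$ in the original coordinates, $T_*$ is the blow up time. By \eqref{modeq}, $x(t)$ converges to a point $x_*$, and $|x(t)-x_*|+\lambda(t)\lesssim\eta(T_*-t)$.

We use the Bubbling Theorem of \cite{OT}. Suppose that a finite energy solution blows up at $(T_*,x_*)$, and that its energy in $\{|x-x_*|\le\gamma(T_*-t)\}$ does not tend to zero, for some $\gamma<1$. The theorem gives points $(t_n',x_n')\to(T_*,x_*)$ and scales $r_n=o(T_*-t_n')$ along which the rescaled solutions converge, modulo gauge, in $H^1_{loc}([-\frac12,\frac12]\times\R^4)$. The limit is a Lorentz transform of a nontrivial static solution.

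Our solution satisfies this hypothesis. If $b$ were bounded below, we would have $\|F(t)\|_{L^4}\lesssim(T_*-t)^{-1}$, and the limit would be flat. So $\liminf b=0$. By \eqref{mono}, $b\to0$ and $v$ converges. In particular $\lambda=o(T_*-t)$.

In the adapted frame, $E$ and $W$ now tend to zero in $L^4$. Any local limit is anti-self-dual, not flat, and of energy less than $2m_0$. As in Lemma \ref{lem:orb}, it is $Q$. By \eqref{decF}, the energy in $\{M\le r\lesssim1/b\}$ is $O(M^{-10/3}+K^2b^2)$. Hence the energy in the cone tends to that of the boosted instanton, which is $m_0(1-|v_*|^2)^{-1/2}$.

\step3{The lower bound on $\lambda$}
For $|v'-v_j|\le b_j$ define, in the frame $(\lambda_j,x_j,v')$,
\[
H_j(v')=\int\chi_R\,(h-v'\cdot J)\,dy,\qquad M_j=\min_{v'}H_j(v').
\]
By \eqref{Y} and \eqref{Pval}, $H_j(v')=\frac12(m_2b_j^2+m_0|w|^2)+o(b_j^2)$ with $|w|\simeq|v'-v_j|$. So $M_j\simeq b_j^2$, and every minimizer is within $o(b_j)$ of $v_j$.

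Let $v'$ be a minimizer for $M_{j+1}$. Then $|v'-v_j|=o(b_j)$, and the frame $(\lambda_j,x_j,v')$ is comparable on $[t_j,t_{j+1}]$. By \eqref{decE}, $\int_{r\simeq R}h\lesssim K^2b_j^{5/2}$. The flux through the cut-off over this time interval is thus $O(K^2b_j^{5/2}R^{-1}b_j^{-1})=O(K^2b_j^{9/4})$. Replacing the cut-off by the one used at $t_{j+1}$ costs $O(K^2b_j^{5/2})$. Therefore
\[
M_{j+1}\ge H_j(v')-CK^2b_j^{9/4}\ge M_j-CK^2M_j^{9/8}.
\]
It follows that $M_j\gtrsim j^{-8}$ and $b_j\gtrsim j^{-4}$ for $j\ge1$. Since $j\simeq|\log(T_*-t_j)|$ for large $j$, this completes the proof of (ii).

\step4{The rebound}
For data outside $\cM$, let $t_e$ be the first $t_j$ with $|\ell_j|>\e_1$. From this time on we iterate Proposition \ref{prop:nl} with $\sigma=\frac34$. Up to $o(1)$, each iteration acts by
\[
\lambda\mapsto\lambda\,|1-\tfrac34\hat p|,\qquad\hat p\mapsto\frac{\hat p-\frac34}{|\hat p-\frac34|},\qquad b\mapsto b .
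\]
This is free motion along a line in $\HH$ whose distance to the origin is $\lambda|\im\hat p|\ge\frac12\e_1\lambda(t_e)$. After a number of iterations depending only on $\e_1$, we therefore have $\re\hat p\le-\frac12$. During this time $\lambda\simeq\lambda(t_e)$.

The condition $\re\hat p\le-\frac12$ is then preserved, $\lambda$ is increasing, and each iteration multiplies $\lambda$ by at least $\frac32$. By \eqref{newpar}, $\nu/b^2\le3^kCK$ after $k$ iterations. So the hypothesis $\nu\le b^{19/10}$ holds for $k\le c|\log b(t_e)|$. This gives the time $t_r$.

Now let the data tend to a point of $\cM$, and fix $j$. By \eqref{tiny} and continuity, eventually $t_e>t_j$, and $t_j,\lambda_j,b_j$ converge to their values for the limit solution. By step 1,
\[
t_e-t_j\lesssim\lambda_j/b_j,\qquad b(t_e)\lesssim Kb_j,\qquad\lambda(t_e)\le\lambda_j .
\]
Letting $j\to\infty$ proves (iii).

\step5{A chart}
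Let $(A^*,E^*)\in\cM$, normalized so that $\lambda=1$ and $x=0$. Let $\Pi_A=1-d_A(d_A^*d_A)^{-1}d_A^*$ be the projection onto fields which satisfy the Gauss law. Since $d_A^*d_A$ is coercive on $\dot H^1$, elliptic regularity shows that $\Pi_A$ acts on $H^3$ and on $H^\infty$, and depends smoothly on $A\in A^*+H^4$.

For $\alpha\in\im\HH\simeq\R^3$ set $E_\alpha=\Pi_{A^*}(\chi_R\,\iota_{\alpha x}F_{A^*})$. The form $\iota_{\alpha x}B_Q$ is orthogonal to gradients. So, as in step 2 of Lemma \ref{lem:var}, the projection changes this field by $o(|\alpha|)$ in $L^2$. Let $\mathcal Y$ be the space of pairs $\beta=(A',E')\in H^\infty\times H^\infty$ with $d_{A^*}^*E'=0$ and $E'$ orthogonal to every $E_\alpha$. We give it the $H^4\times H^3$ norm. The map
\[
(\alpha,\beta)\mapsto\big(A^*+A',\ \Pi_{A^*+A'}(E^*+E_\alpha+E')\big)
\]
parametrizes a neighborhood of $(A^*,E^*)$ in $\cX$.

A tangent vector $(\delta\alpha,\delta\beta)$ gives a variation $\delta A$ of the temporal gauge solution. Solve $\Box\phi=D^\mu\delta A_\mu$ with zero initial data. Then $a=\delta A+D\phi$ is a linearized field, and it induces the same variation of all gauge invariant quantities.

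At the base point, a vector with $\delta\beta=0$ gives $a(0)=0$ and $\pa_ta(0)=(0,E_{\delta\alpha})$. Thus $\kappa=0$, $N\lesssim|\delta\alpha|$ and $\mu=\delta\alpha\,y+o(|\delta\alpha|)$. By \eqref{dP}, the inequalities \eqref{cone} hold strictly. By continuity there is $c_*>0$ such that, near the base point,
\begin{equation}\label{incone}
\delta\alpha\ne0,\quad\|\delta\beta\|\le c_*|\delta\alpha|\quad\Longrightarrow\quad a\in\cC(0).
\end{equation}

The total variation of $\ell_j$, which takes into account that of $t_j$, is the variation along $a+\iota_{\xi_j}F$, where $\xi_j=(\delta t_j,\delta x_j)$. For $j\ge1$ this field has $\delta x=0$ at time $t_j$. Its $\delta\log\lambda$ at $t_j$ equals that of $a$ at time $0$, because $\lambda_j=2^{-j}\lambda_0$. It is therefore the field obtained by iterating Proposition \ref{prop:cone}. Hence, for the vectors in \eqref{incone}, and wherever $\ell_{j+1}$ is defined,
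\begin{equation}\label{expand}
\delta\ell_j\ne0,\qquad|\delta\ell_{j+1}-2\,\delta\ell_j|\le\tfrac14|\delta\ell_j| .
\end{equation}

\step6{The graph transform}
Fix $\beta$. Suppose that $\ell_j$ maps a set of parameters $\alpha$ diffeomorphically onto a closed ball of center $\ell^\circ$ and radius $r$, contained in $\{|\ell|<\e_1\}$. By \eqref{expand}, the map $G_j=\ell_{j+1}\circ\ell_j^{-1}$ satisfies $\|DG_j-2I\|\le\frac14$. So it expands distances by at least $\frac74$. By the contraction principle, its image contains the ball of center $G_j(\ell^\circ)$ and radius $\frac74r$.

Take first $\beta=0$. Start from a small ball around $\ell_0(0)$, and pass successively to the balls of center $\ell_j(0)$ and radius $\min((\frac32)^jr_0,\frac12\e_1)$. By \eqref{tiny}, they lie in $\{|\ell|\le\frac34\e_1\}$. After finitely many steps, say $j_0$, the ball contains a neighborhood of $\mathcal B=\{|\ell|\le\frac14\e_1\}$. We now use the smooth dependence on $\beta$ of these finitely many steps. For small $\beta$ we obtain compact sets $\Omega_{j_0}(\beta)$, all containing a fixed neighborhood of $\alpha=0$, which $\ell_{j_0}$ maps diffeomorphically onto $\mathcal B$.

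For $j\ge j_0$ put
\[
\Omega_{j+1}(\beta)=\{\alpha\in\Omega_j(\beta):\ell_{j+1}\in\mathcal B\}.
\]
By \eqref{half}, $G_j(0)=o(1)$. So by induction $\ell_{j+1}$ maps $\Omega_{j+1}(\beta)$ diffeomorphically onto $\mathcal B$, and $G_j^{-1}(\mathcal B)$ lies in the interior of $\mathcal B$. The diameters of these nested compact sets decrease geometrically. Their intersection is a single point $\varphi(\beta)$. By \eqref{tiny}, it is the only point of $\cM$ in $\Omega_{j_0}(\beta)$.

Let $\varphi_j(\beta)$ be the zero of $\ell_j$ in $\Omega_j(\beta)$. By the implicit function theorem, $\varphi_j$ is $C^1$ along segments. Tangent vectors to its graph have $\delta\ell_j=0$, so by \eqref{expand} they do not satisfy the condition in \eqref{incone}. Hence $\varphi_j$ is Lipschitz with constant $1/c_*$, and so is $\varphi=\lim\varphi_j$. This proves (i).

\step7{Equivariant data}
For an equivariant solution, uniqueness of the adapted frame gives $x=v=0$. The vector $\im q$ is invariant under all rotations, so it vanishes. Hence every equivariant element of $\cU$ lies in $\cM$. For small $b>0$, the data $(Q,b\,\iota_xB_Q)$ have $W=0$ and $\nu=0$. They belong to $\cU$, and so $\cM\ne\emptyset$.

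It remains to check that the data of \cite{RR} belong to $\cU$. For a solution $u$ of \eqref{eqv} put $\mathsf w=\pa_ru+(1-u^2)/r$. Then $|E|$ and $|W|$ are constant multiples of $|\pa_tu|/r$ and $|\mathsf w|/r$, and
\[
\|DW\|^2\lesssim\int\Big(|\pa_t\mathsf w|^2+|\pa_r\mathsf w|^2+\frac{\mathsf w^2}{r^2}\Big)r\,dr .
\]
Write $U=(1-r^2)/(1+r^2)$ for the profile of $Q$. After scaling, the data of \cite[Definition 5.1]{RR} are $(P_{B_1},b_0r\pa_rP_{B_1})$, up to an error $O(b_0^{20})$ in the norm $\mathcal H^2$ of that paper. By \cite[Proposition 3.1]{RR} and the definition of $P_{B_1}$,
\[
|\pa_r^k(P_{B_1}-U)|\lesssim b_0^2\,\frac{r^{2-k}}{1+r^2}\qquad(k\le2),
\]
and $P_{B_1}$ is constant for $r\ge2|\log b_0|/b_0$. We have $\mathsf w=0$ for $u=U$. Also $\pa_t\mathsf w=(\pa_r-2u/r)\pa_tu$ and $(\pa_r-2U/r)(r\pa_rU)=0$. It follows that $\nu\lesssim b_0^2$, $\int h\lesssim b_0^2$ and $p=b_0(1+o(1))$, and that the data are close to $Q$ in $\dot H^1\cap\dot H^2$. The implicit constants depend only on the fixed constant $M$ of \cite{RR}. So these data belong to $\cU$ when $K$ is large and $b_0$ is small. Together with (i), this proves (iv) and completes the proof of Theorem \ref{thm}.\qed

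\appendix
\section{Some linear estimates}

The first estimate rests on refined Kato inequalities, whose use for the decay of Yang--Mills fields goes back to \cite{Ra}.

\begin{lemma}[Weighted bounds]\label{lem:weight}
Let $\phi$ be a $1$-form and $\tau=\frac53$. Alternatively, let $\phi$ be an anti-self-dual $2$-form, $\tau=\frac83$, and let $\cD\phi$ denote $\sqrt2$ times its divergence. Assume that $\phi\in L^4$, $\nabla\phi\in L^2$, and $\phi=0$ for $r\le1$. Assume also that the curvature of $\nabla$ has small enough $L^2$ norm on the support of $\phi$. Then, with $\psi=\min(r,\rho)^\tau$ and uniformly in $\rho\ge1$,
\[
\|\psi\nabla\phi\|+\|\psi\phi/r\|+\|\psi\phi\|_{L^4}\lesssim\|\psi\cD\phi\| .
\]
\end{lemma}

\begin{proof}
Put $k=\frac43$ in the first case and $k=\frac32$ in the second. Then
\begin{equation}\label{kato}
|\nabla\phi|^2\ge k|\nabla_r\phi|^2-C|\cD\phi||\nabla\phi| .
\end{equation}
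Indeed, for a $1$-form, $\nabla_r\phi$ is a sum of isometric images of the three tangential derivatives, up to $O(|\cD\phi|)$. An anti-self-dual form is a vector with three components. Up to $O(|\cD\phi|)$ and a sign, its radial derivative is its tangential curl, whose square is at most twice that of the tangential gradient.

Let $\tau'=r\pa_r\log\psi\in\{0,\tau\}$. The divergence of $\tau\psi^2|\phi|^2y/r^2$ has integral zero. Adding it to $\int\la\nabla\phi,\nabla(\psi^2\phi)\ra$ gives
\[
\int\la\nabla\phi,\nabla(\psi^2\phi)\ra=\int\psi^2\Big(|\nabla\phi|^2+2(\tau+\tau')\Big\la\frac\phi r,\nabla_r\phi\Big\ra+2\tau(1+\tau')\frac{|\phi|^2}{r^2}\Big).
\]
In both cases, and for both values of $\tau'$, we have $(\tau+\tau')^2<2k\tau(1+\tau')$. By \eqref{kato}, the right hand side is therefore at least
\[
c\big(\|\psi\nabla\phi\|^2+\|\psi\phi/r\|^2\big)-C\|\psi\cD\phi\|\,\|\psi\nabla\phi\| .
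\]
Let $\widetilde F$ be the curvature of $\nabla$. By the Weitzenb\"ock formula, the left hand side is at most
\[
C\|\psi\cD\phi\|\big(\|\psi\cD\phi\|+\|\psi\phi/r\|\big)+C\|\widetilde F\|_{L^2(\operatorname{supp}\phi)}\|\psi\phi\|_{L^4}^2 .
\]
The last term is absorbed by the Sobolev inequality.
\end{proof}

For the second estimate, the solution is slow on an interval $I$ of the variable $s$, and a fixed frame is comparable to it. We consider $H^\infty$-valued solutions of
\begin{equation}\label{sys}
D_0a=e-Z_{k(s)},\qquad(1-|v|^2)D_0e-2v\cdot\nabla e+\DD^*\DD a=f .
\end{equation}
In the \emph{vector case}, $a$ is a space-time $1$-form with $\kappa(a)=0$, and $\mu$ is defined from $e$ as after \eqref{split}. In the \emph{scalar case}, $a$ is an $su(2)$-valued function, $\DD=\nabla$, and $k=\mu=0$. In both cases put $n^2=(1-|v|^2)\|e\|^2+\|\DD a\|^2$.

\begin{lemma}[Local decay on average]\label{lem:rage}
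For each $\e>0$ there are $L$ and $C_\e$ such that, if $\eta$ is small and $|I|=L$,
\[
\frac1L\int_I\big(\|\la r\ra^{-3}a\|+|k-\mu|\big)\,ds\le\e\sup_In+C_\e\sup_I\|f\| .
\]
\end{lemma}

\begin{proof}
\step1{The static problem}
First let the background be $Q$, with $v=0$, and with $\iota_kB_Q$ in place of $Z_k$. We claim that $\DD^*\DD$ has no positive eigenvalue. In the standard gauge it has the form $-\pa_r^2-3r^{-1}\pa_r+r^{-2}H_r$. Here $H_r$ is an operator on $S^3$ which commutes with $\mathrm{Spin}(4)$ and whose coefficients are bounded in $r$. On each isotypic component, which is finite dimensional, an eigenfunction $\phi$ with eigenvalue $\Lambda>0$ gives a solution $g=r^{3/2}\phi$ of
\[
g''+\Lambda g=O(r^{-2})\,g .
\]
If $g\neq0$, then $|g'|^2+\Lambda|g|^2$ has a positive limit at infinity. This is impossible for $g\in L^2$, and the claim follows.

The pair $\Phi=(\DD a,e)$ solves
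\[
\pa_s\Phi=\mathcal G\Phi+(0,f),\qquad\mathcal G=\begin{pmatrix}0&\DD\\-\DD^*&0\end{pmatrix}.
\]
The operator $\mathcal G$ is of first order with smooth bounded coefficients, so it is essentially skew-adjoint on $C_c^\infty$. Hence weak solutions in $L^\infty_sL^2$ obey Duhamel's formula. By the claim, the only eigenvalue of $\mathcal G$ is zero.

The component $\DD a$ is orthogonal to $\ker\DD^*$. So the projection $\Phi_c$ of $\Phi$ on the continuous subspace is $(\DD a,e-\iota_\mu B_Q)$. By \eqref{coer} and Rellich's theorem, $\la r\ra^{-3}a$ and $k-\mu=\kappa(e-\iota_\mu B_Q)$ are compact linear functions of $\Phi_c$.

The RAGE theorem \cite[Theorem 5.8]{CFKS} states that, for a compact operator $\mathcal K$, the time average over $[0,L]$ of $e^{-s\mathcal G}\mathcal K^*\mathcal Ke^{s\mathcal G}$ tends to zero in norm on the continuous subspace as $L\to\infty$. We bound the Duhamel term by $L\sup\|f\|$. For $L$ large, this proves the inequality with constants $\e/2$ and $CL$. By scaling, translation and norm continuity of the compact operators, $L$ can be chosen uniformly for $\lambda\in[\frac15,2]$ and $|\bar y|\le1$.

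\step2{Passage to the limit}
Take this $L$ and $C_\e=2CL$. Suppose that the inequality fails along a sequence with $\eta\to0$, and normalize $\sup n+\sup\|f\|=1$. Use the gauge of Lemma \ref{lem:orb} on the first slice, and extend it by $A_0=0$. Then $\pa_sA=E\to0$ in $L^4$. So the slice connections converge in $L^4_{loc}$, uniformly on $I$, to one rescaled translate of $Q$. By \eqref{Z}, the $Z_X$ converge in $L^2$ to the corresponding zero modes.

Differentiating $\kappa(a)=0$ gives $k=\kappa(e)+O(b)$. By \eqref{coer} and \eqref{sys}, $a$ is bounded in $L^\infty_sH^1_{loc}$ and $\pa_sa$ in $L^\infty_sL^2_{loc}$. Likewise $e$ is bounded in $L^\infty_sL^2$ and $\pa_se$ in $L^\infty_sH^{-1}_{loc}$. After extraction, $\la r\ra^{-3}a$ converges in $C(I;L^2)$, and $e(s)$ converges weakly in $L^2$ for each $s$.

The left hand side of the inequality therefore converges. Since $v\to0$, the limit is a weak solution of the static problem. This contradicts step 1.
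\end{proof}

\end{document}
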